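# Quantum Fault Tolerance against Almost-Linear Adversarial Noise without a Noiseless Classical Computer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quantum circuits in which an unbounded adversary with quantum memory corrupts $t$ of the $N$ qubits after every layer. Measurement outcomes, decoders and control bits occupy the same noisy qubits as the data.

We compile every circuit of width $k$ and depth $T$ into one of width $N\le k^{1+\delta}$ and depth $T\cdot2^{O(\sqrt{\log k})}$. It tolerates $t=N/2^{O(\sqrt{\log k})}$ corruptions per layer, with error at most $T\exp(-2^{\sqrt{\log k}})$. Breuckmann, Golowich and Vazirani (FOCS 2026) obtained this tolerance with width $k^{5+\delta}$, assuming free noiseless classical computation. We remove that assumption. We also prove that, without it, the error cannot be zero even for $t=3$.

Our construction builds on the disposable shares that Olkowski introduced for quantum Byzantine agreement. Two commuting sequences of share transfers, one growing while the other is undone, form a quantum memory of fixed width with a shallow decoder. Byzantine agreement with hidden coins then lets noisy gates run this decoder.

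## 1 Introduction

The threshold theorem of Aharonov and Ben-Or [1] builds a reliable quantum computer entirely from unreliable parts, provided that faults occur at random. Adversarial faults are harder to handle. An adversary can concentrate its budget on the smallest essential part of a circuit, and can do so again at every step.

Breuckmann, Golowich and Vazirani [2] recently showed how to tolerate $N^{1-o(1)}$ adversarial faults per step. Their circuits are assisted by a classical computer that takes no time and cannot be attacked. They point out that this assumption may obstruct the approach to quantum PCPs proposed in [3], and they suggest fault detection as a way around it in that setting. For computation, the assumption remains.

Storing classical data in a code does not suffice to remove it. The decoder receives raw measurement outcomes, and the adversary can give different parts of the decoder different versions of one outcome. These parts must reach agreement before they can produce a consistent correction. This leads to our question:

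> *Can a quantum circuit withstand an almost-linear number of adversarial faults per step when none of its components is reliable?*

We show that it can (Theorem 1), and that a positive error probability is unavoidable (Theorem 2).

### 1.1 Model and complexity measures

A *physical circuit* is a fixed sequence of layers on $N$ qubits. A layer applies gates to disjoint sets of at most three qubits, with no geometric restriction. The gates are:

- $X$, $Z$, $H$, CNOT, CZ and CCZ;
- *classical gates*, which measure their qubits and overwrite them with a fixed function of the outcomes or with fair random bits;
- $X$ and $Z$ controlled by a measured qubit.

Reset is a classical gate. The circuit keeps no information outside its $N$ qubits.

The adversary knows the circuit and has an unbounded quantum memory, initially in a fixed state. Before the first layer and after every layer, it selects at most $t$ qubits by measuring its memory. It then applies an arbitrary channel to these qubits and its memory. Each selected qubit counts as one *fault*. The adversary has no access to other qubits or to what the gates have discarded.

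A *logical circuit* is a unitary circuit on $k$ qubits, of depth $T\ge1$, over the universal gate set $H$, $X$, CNOT, Toffoli. Logarithms are binary. Hidden constants may depend on a fixed $\delta>0$.

### 1.2 Main results

**Theorem 1** (Section 6). *Fix $\delta>0$ and let $k$ be sufficiently large. For every logical circuit $U$ there are physical circuits with*
$$N\le k^{1+\delta},\qquad \text{depth }T\cdot2^{O(\sqrt{\log k})},\qquad t=N/2^{O(\sqrt{\log k})}$$
*that achieve the following against every adversary, where $\xi=T\exp(-2^{\sqrt{\log k}})$.*

*(a) Quantum input and output. Encoding, running the attacked circuit, and recovering gives a channel within diamond distance $2\xi$ of $U$. The ideal encoding and recovery maps depend only on $k$ and $\delta$.*

*(b) No ideal step. The circuit starts from $|0^N\rangle$. Except with probability $\xi$, at least 99% of a designated output register, of size at least $k$, holds the same bit. The majority bit is within statistical distance $\xi$ of a measurement of the first qubit of $U|0^k\rangle$.*

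**Theorem 2** (Section 7). *Let $S_0,S_1\subseteq\{0,1\}^N$ be at Hamming distance at least $7$. Suppose that a physical circuit starts from $|0^N\rangle$, and that its measured output always lies in $S_0\cup S_1$ under every pattern of at most three Pauli faults per step. Then its fault-free output lies in one of the two sets with probability $1$.*

Thus part (b) is impossible with $\xi=0$ and $t\ge3$, at any width and depth, even when $U$ is one Hadamard gate.

| Work | Faults per step | Noiseless classical computer | Width |
|---|---|---|---|
| [1] | random, constant rate | not used | $k\operatorname{polylog}(kT)$ |
| [4], as reported in [2] | adversarial, $O(N^{1/3})$ | used | – |
| [2] | adversarial, $N/2^{O(\sqrt{\log k})}$ | used | $k^{5+\delta}$ |
| Theorem 1 | adversarial, $N/2^{O(\sqrt{\log k})}$ | not used | $k^{1+\delta}$ |

Our depth overhead has the same form as that of [2]. We do not reach a constant fraction of faults in this model.

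### 1.3 Relation to earlier constructions

Our starting point is Olkowski's disposable transfer [5], which develops the share forwarding of King and Saia [6]. Each holder packs its shares into one block, re-encodes the block coherently, and sends the outputs through a sparse graph to a larger committee. A backward marking argument shows that corruptions at successive levels do not accumulate.

Such transfers enlarge the encoding at every step, so they cannot support a long computation. We run two sequences of them in opposite directions and extend the marking argument to two dimensions. We also take from [5, 6] the idea of carrying a separate hidden word for each level of a tree, and opening it only after the votes are fixed.

### 1.4 Related work

**Adversarial faults.** Gál and Szegedy [7] and Harrow, Hastings and Rao [8] studied classical circuits with adversarial faults in every layer. Our evaluation of an already encoded classical input follows Spielman [9] and the tensor-code schemes described in [2]. Our test is a simple case of the local testability of tensor codes [10].

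**Codes.** Cascades of error-reducing codes are due to Spielman [11], with a quantum version in [12]. Commuting left and right group actions and robust local products underlie good locally testable and quantum LDPC codes [13, 14]. Our intermediate encodings are subsystem products, as in [2]. Transversal multiplication of polynomial codes appears in [1], and addressable versions appear in [15].

**Agreement.** We use Rabin's random threshold [16], rotating coin committees as in Chor and Coan [17], and the inner-product extractor [18]. Theorem 2 is a quantum counterpart of the impossibility of agreement under mobile faults [19].

**Organization.** Section 2 outlines the construction. Section 3 specifies the encodings and an interface for classical control. Section 4 gives the quantum procedures, Section 5 implements the interface, and Section 6 combines them. Section 7 can be read independently.

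## 2 Overview of the construction

**A memory of fixed width.** A *ladder* consists of $m=O(\log k)$ disposable transfers, each multiplying the number of shares by six. Shares are indexed in part by a group. One ladder routes them by left multiplication and the other by right multiplication, so the two commute. We alternately add a layer of the first and remove a layer of the second. After $m$ rounds, the old ladder and its errors are gone.

**Decoding.** An error at a moment with $i$ left layers and $j$ right layers is placed at the grid point $(i,j)$. Local decoding either removes it or moves it to $(i-1,j)$ or $(i,j-1)$. Outside a few rows and columns, the errors shrink geometrically, and none reaches the logical qudits at $(0,0)$. The decoder has almost-linear size and tolerates a few wrong input and output bits.

**Running the decoder on noisy gates.** We encode the measurement outcomes in a classical tensor code, merging small blocks into larger ones. Before each merge, the parent tests every child's word and agrees on whether to accept it. The children supply the coins for this agreement, one per phase. Once the input is encoded, the remaining classical computation is deterministic.

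## 3 Encodings and the controller interface

Put $\theta=1/600$ and $\alpha=\theta^2/32$. Fix $K\ge2$ with $K^{\delta/2}\ge6$. Choose $\lambda>0$ so small that
$$\gamma:=4\lambda^2/\alpha^2\quad\text{satisfies}\quad \zeta:=2\gamma/\alpha\le1/(6K^2).$$
Section 3.2 fixes a constant $p$ divisible by $100$. Put $D=6p$ and $s=\theta D=p/100$. Lemma 3.1 then fixes a constant power of two $q$. A qudit over $\mathbb F_q$ consists of $\log q$ qubits in a self-dual basis, so its Fourier transform is $H$ on each qubit.

### 3.1 Share encoders

An *encoder* is a matrix $M\in GL_D(\mathbb F_q)$ whose inputs are divided into $p$ *data* coordinates, some *pad* coordinates and some *check* coordinates. It prepares the pads in the uniform superposition $|+\rangle$ and the checks in $|0\rangle$, and applies $|z\rangle\mapsto|Mz\rangle$. Its code is $C(M)=\{M(x,r,0)\}$, where $x$ ranges over data and $r$ over pads. Fourier conjugation gives the *dual encoder* $M^*$, which is $M^{-\mathsf T}$ with pads and checks exchanged.

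The encoder $M_A$ has $p$ pads and $4p$ checks. It takes the superposition of all polynomials of degree less than $2p$ whose values at $p$ fixed points are the data, and evaluates them at $D$ other points. The codes $C(M_A)$ and $C(M_A^*)$ are MDS, with distances $4p+1$ and $p+1$.

Call a row or column of a $D\times D$ matrix *heavy* if it has more than $s$ nonzero entries.

**Lemma 3.1** (Local decoding; proof in Appendix A). *For large $q$ there is an encoder $M_B$ with the following properties. Let $C\in\{C(M_A),C(M_A^*)\}$ and $C'\in\{C(M_B),C(M_B^*)\}$ have parity-check matrices $H_1,H_2$. Both codes have distance greater than $6s$. From the syndrome $H_1zH_2^{\mathsf T}$ of a matrix $z$, one can compute $\hat z$ such that*
$$z-\hat z=a+b,$$
*where the columns of $a$ lie in $C$ and the rows of $b$ lie in $C'$. If $z$ has at most $s$ heavy columns and at most $s$ heavy rows, then $a$ can be taken supported on the heavy columns and $b$ on the heavy rows.*

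### 3.2 Ladders

Let $G$ be a 2-group with $k\le|G|=O(k)$ and a constant-degree Cayley walk whose nontrivial singular values are at most $\lambda$. To obtain one, reduce the kernel of $SL_3(\mathbb Z)\to SL_3(\mathbb Z/2)$ modulo $2^r$. These groups have order $2^{8(r-1)}$ and are expanders by property (T) [20], so a power of the lazy walk suffices. Let $m\ge2$ be least with $K^m\ge|G|$, and put
$$\Sigma_0=[p],\qquad V_i=[6]^{i-1},\qquad \Sigma_i=V_i\times[D]\quad(1\le i\le m).$$

Constant-degree expanders exist on any number of vertices and decompose into permutations. Take their products with the Cayley walk. For a constant $p$ and every $i$, this gives permutations $\pi_1,\dots,\pi_p$ of $V_i$ and elements $\sigma_1,\dots,\sigma_p$ of $G$ such that the walk $(v,g)\mapsto(\pi_lv,\sigma_lg)$ has nontrivial singular values at most $\lambda$.

Layer $i$ of the *left ladder* maps qudits indexed by $\Sigma_{i-1}\times G$ to qudits indexed by $\Sigma_i\times G$. It has one encoder, called a *block*, for each $(v,g)\in V_i\times G$. The outputs of this block are $((v,d),g)$ for $d\in[D]$.

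In layer 1, qudit $(l,g)$ is input $l$ of block $g$. For later layers, write $d=(c,l)\in[6]\times[p]$. Output $((v,d),g)$ becomes input $l$ of block $((\pi_lv,c),\sigma_lg)$ in the next layer. The *right ladder* uses $g\sigma_l^{-1}$ in place of $\sigma_lg$.

Fix a set of layer-$(i+1)$ blocks of density $\mu$. The fraction of its outputs that a random layer-$i$ block sends to this set has mean $\mu$ and variance at most $\lambda^2\mu$. By Chebyshev's inequality:

> **(E)** If $\mu\le\alpha/2$, at most a $\gamma\mu$ fraction of the layer-$i$ blocks send more than $\alpha D$ outputs to the set.

### 3.3 Registers and their errors

Let $\Omega_{i,j}=\Sigma_i\times G\times\Sigma_j$. A *row* of $\Omega_{i,j}$ fixes the first coordinate, and a *column* fixes the last. Left layers act on every column and right layers on every row. Their linear maps commute because left and right multiplication commute.

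A *register* has logical qudits indexed by $\Omega_{0,0}$. Its *$A$-form*, on $\Omega_{m,0}$, results from the left ladder with encoder $M_A$. Its $A^*$-form uses $M_A^*$. Its *$B$-form*, on $\Omega_{0,m}$, results from the right ladder with $M_B$. Each form has
$$N_0=p^2\,6^m|G|=O(k^{1+\delta/2})$$
qudits.

Write $\mathcal V_i$ for the isometry of layer $i$. An *$A$-form with errors* is an operator
$$E_m\mathcal V_m\cdots E_1\mathcal V_1E_0,$$
where $E_i$ is a Pauli operator supported on a set $Y_i\subseteq\Omega_{i,0}$. The sets, and the errors, are *$\eta$-sparse* if $Y_i\subseteq I_i\cup L_i$, where:

- $I_i$ has density at most $\eta$ and is *invariant*, meaning that membership does not depend on the $G$-coordinate;
- $L_i$ has density at most $\eta K^{i-m}$.

The same definitions apply to the other forms. Sparsity parameters add under unions.

### 3.4 The controller interface

In a circuit of classical gates, a fault reads a bit and overwrites it.

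**Proposition 3.2** (Controller; proof in Section 5). *Let $W$ be large, and let $f:\{0,1\}^W\to\{0,1\}^W$ have a layered Boolean circuit of width $W$, depth $d$, and bounded fan-in and fan-out. For some $\Lambda=2^{O(\sqrt{\log W})}$, there is a circuit of classical gates of width $W\Lambda$ and depth $d\Lambda$ with the following property.*

*Fix an input $y$ and an adaptive adversary that makes at most $F\le W/\Lambda$ faults in total. Except with probability $\exp(-2^{1.5\sqrt{\log W}})$, there is a $y'$ within Hamming distance $\Lambda F$ of $y$ such that the output is within distance $\Lambda F$ of $f(y')$.*

## 4 Transfers and logical gates

### 4.1 Marking on one ladder

**Lemma 4.1.** *Let $Y_i\subseteq\Sigma_i\times G$ have density at most $y_i\le\alpha^2/4$, where $y_{i+1}\le Ky_i$. Working backward, mark a layer-$i$ block if more than $s/2$ of its outputs lie in $Y_i$ or enter marked blocks. Then the marked blocks of layer $i$ have density at most $2y_i/\alpha$.*

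*Proof.* A marked block has more than $s/4\ge\alpha D$ outputs of one of the two kinds. By Markov's inequality, (E) and induction, the density is at most $y_i/\alpha+2\gamma y_{i+1}/\alpha\le2y_i/\alpha$. ∎

**Corollary 4.2.** *Put $\eta_0=\alpha^2/(4p^2K)$. Given $\eta_0$-sparse sets $Y_i\subseteq\Omega_{i,0}$, mark blocks in the same way with threshold $s$. Then $Y_0=\emptyset$ and no block of layer 1 is marked.*

*Proof.* A nonempty invariant subset of $\Omega_{0,0}$ has density at least $p^{-2}$, and $|L_0|\le p^2\eta_0<1$. Hence $Y_0=\emptyset$.

Within each of the $p$ columns, densities are at most $p$ times their overall values. Apply Lemma 4.1 there to $(I_i)$ and $(L_i)$ separately. Every block marked with threshold $s$ is marked in one of these two processes. In layer 1, the first process marks all blocks or none, and its density is below one. The second marks at most $2pK\eta_0/\alpha<1$ blocks. ∎

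### 4.2 Marking on two ladders

Call $(i,j)$ *interior* if $i,j\ge1$ and $i+j\le m+1$. There we identify a left block with its $D$ outputs in a column, and a right block with its $D$ outputs in a row. For $(v,g,w)\in V_i\times G\times V_j$, the positions $((v,d),g,(w,d'))$ form a *cell*. A cell is a $D\times D$ matrix whose columns are left blocks and whose rows are right blocks.

Start with marked sets $S_{i,j}\subseteq\Omega_{i,j}$ at the interior points with $i+j=m+1$. Process all interior points in decreasing order of $i+j$, as follows.

- A block is *heavy* if it has more than $s$ marked positions.
- A cell is *bad* if it has more than $s$ heavy left blocks or more than $s$ heavy right blocks.
- A block *fails* if it is heavy or lies in a bad cell.
- Inputs of failed left blocks join $S_{i-1,j}$. Inputs of failed right blocks join $S_{i,j-1}$.

**Lemma 4.3.** *If the initial sets have density at most $\varepsilon$, and $\varepsilon$ is below a suitable constant, then the families $(S_{i,0})_i$ and $(S_{0,j})_j$ are $O(\varepsilon)$-sparse.*

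*Proof.* We define a second process that ignores overloaded rows and columns, show that it contracts, and then account for what it ignored.

*The second process.* Start with $L_{i,j}=S_{i,j}$ for $i+j=m+1$. At an interior point, call a row or column *overloaded* if $L_{i,j}$ has density greater than $\alpha/2$ in it. Delete these lines from $L_{i,j}$ to obtain $L^\circ_{i,j}$.

A cell is *crowded* if it has more than $s^2/8=4\alpha D^2$ positions in $L^\circ$. A block is *active* if it has more than $s/2$ positions in $L^\circ$ or lies in a crowded cell. For $i+j\le m$, put $L_{i,j}=P_{i,j}\cup Q_{i,j}$. Here $P_{i,j}$ consists of the inputs of active left blocks at $(i+1,j)$, and $Q_{i,j}$ of the inputs of active right blocks at $(i,j+1)$. Only interior points have active blocks.

*Contraction.* Let $\mu_r$ be the largest density of an $L_{i,j}$ with $i+j=r$. Markov's inequality gives
$$\mu_{r-1}\le2\,(2/\theta+8/\theta^2)\,\mu_r\le\mu_r/\alpha.\tag{1}$$

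Consider an interior point with $i+j=r\le m$. Apply (E) in each column that is not overloaded. At most a $\gamma\mu_r$ fraction of the left blocks have more than $\alpha D$ positions in $P\cap L^\circ$. The same holds for right blocks and $Q$.

A crowded cell has more than $2\alpha D^2$ positions in $P\cap L^\circ$ or in $Q\cap L^\circ$. It therefore contains more than $\alpha D$ of these exceptional blocks in one direction. So crowded cells have density at most $2\gamma\mu_r/\alpha=\zeta\mu_r$.

Now let $r\le m-1$. An active left block outside crowded cells has more than $s/4$ positions in $P\cap L^\circ$ or more than $s/4$ in $Q$. The first case has density at most $\gamma\mu_r$.

In the second case, its positions enter $D$ right blocks that form one cell at $(i,j+1)$. More than $s/4$ of those blocks are active, which forces that cell to be crowded. This map from left blocks to cells is $p$-to-one, so the second case has density at most $\zeta\mu_{r+1}$. Adding the symmetric bound for right blocks gives
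$$\mu_{r-1}\le4\zeta\mu_r+2\zeta\mu_{r+1}.$$
Using (1) for the first two steps and $\zeta\le1/(6K^2)$ afterward, we obtain
$$\mu_r\le(K\varepsilon/\alpha^2)\,K^{r-m}.\tag{2}$$

*Ignored lines.* Let $R_i\subseteq\Sigma_i$ index the rows overloaded at $(i,j)$ for some $j$. Summing (2) over $j$ shows that $R_i$ has density $O(\varepsilon)$. Apply Lemma 4.1 to the sets $R_i\times G$. Its marks do not depend on $g$, so we may call $v\in V_i$ *dead* when its blocks are marked.

Call a row dead if it lies in $R_i$ or is an input or output of a dead vertex. Dead rows have density $O(\varepsilon)$, and a live vertex has at most $s/2$ dead output rows. Since $|V_1|=1$, no row of level 0 is dead. Define dead columns symmetrically.

We claim that $S_{i,j}$ lies in the union of $L_{i,j}$ and the dead lines. Assume this at an interior point, and take a failed left block in the cell $(v,g,w)$. If $v$ or the block's column is dead, its inputs lie in dead lines.

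Otherwise both $v$ and $w$ are live. If the block is heavy, it has more than $s/2$ positions in $L^\circ$. If the cell is bad, more than $s/2$ parallel heavy blocks lie in live lines, so the cell has more than $s^2/4$ positions in $L^\circ$. In both cases the block is active. Right blocks are symmetric, which proves the claim. Dead lines are invariant, so (2) completes the proof. ∎

### 4.3 Transferring a register

The following procedure changes a $B$-form into an $A$-form. The transfers from $A$ or $A^*$ to $B$ are symmetric.

> **Transfer.** For $i=1,\dots,m$, with $j=m+1-i$:
> 1. Apply left layer $i$. The register now occupies $\Omega_{i,j}$.
> 2. Apply $M_B^{-1}$ to the blocks of right layer $j$. Measure their checks in the computational basis and their pads in the Fourier basis.
>
> After the loop, give all outcomes to the decoder and apply the Pauli correction it returns.

Apart from the decoder, this takes width $O(N_0)$ and depth $O(m)$. A *slip* is a one-qubit Pauli fault, a wrong bit in the decoder's input, or a wrong bit in its output.

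**Lemma 4.4** (Transfer Lemma). *There are constants $\varepsilon_1,c_1>0$ and a decoder of width $N_0m^{O(1)}$ and depth $m^{O(1)}$ with the following property. Apply the transfer to a $B$-form with arbitrary errors, with at most $\varepsilon N_0$ slips, where $\varepsilon\le\varepsilon_1$.*

*For each outcome string, the resulting operator is a scalar times an $A$-form whose errors at levels $i\ge1$ are $c_1\varepsilon$-sparse. Its level-0 error has no $X$-part if the $X$-parts of the input errors are $(\eta_0/2)$-sparse. The same holds for $Z$.*

*Proof.* The input errors lie at the points $(0,j)$. Move each slip through the adjacent constant-size Clifford gates. It becomes a Pauli error on $O(1)$ positions at a point $(i,m+1-i)$ or at $(m,0)$. In particular, a wrong outcome is a flip just before its measurement. We treat $X$-errors. Fourier conjugation gives the argument for $Z$-errors, with the dual encoders.

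*What is measured.* At each moment, change coordinates by inverting all the left and right matrices currently present. Each qudit then has a left type and a right type. A type is data, or a pad or check of a specified layer.

Linear bijections preserve the all-$|0\rangle$ and all-$|+\rangle$ states. They also preserve measurements in either basis, up to linear processing of the outcomes. In the new coordinates, step 1 therefore just appends qudits in $|0\rangle$ and $|+\rangle$. Step 2 just measures the qudits whose right type belongs to layer $j$. The logical qudits, of type (data, data), are untouched.

For a vector $z$ on $\Omega_{i',j'}$, let $d_Az$ and $c_Az$ be the data and check parts obtained by inverting its left blocks. Define $d_B,c_B$ for right blocks. The *effect* of the error $X^z$ is the family
$$\Phi_{i,j}(z)=c_Ac_B\,d_A^{\,i'-i}d_B^{\,j'-j}z\qquad(i\le i',\ j\le j'),$$
with all other components zero. We omit $c_A$ when $i=0$ and $c_B$ when $j=0$.

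Effects add. The outcomes reveal the components of the total effect with $j\ge1$, since those qudits would otherwise read zero. The components with $j=0$ determine the $X$-error on the output, since $X$ acts trivially on its pads. Finally,
$$c_Az=0\ \Rightarrow\ \Phi(z)=\Phi(d_Az),\qquad c_Bz=0\ \Rightarrow\ \Phi(z)=\Phi(d_Bz).\tag{3}$$

*Interior decoding.* The decoder visits the interior points in decreasing order of $i+j$ and makes a guess at each. We maintain that the errors minus the guesses have the same effect as a family of vectors $z_{i,j}$ at the unvisited points. At interior points, $z_{i,j}$ is supported on $S_{i,j}$, where the marking starts from the slips.

When $(i,j)$ is visited, only $z_{i,j}$ contributes to component $(i,j)$. After subtracting the effect of its guesses, the decoder therefore knows the syndrome of $z_{i,j}$ in every cell. It guesses by Lemma 3.1. The difference is a sum of codewords on failed left blocks and failed right blocks. By (3), these move to $S_{i-1,j}$ and $S_{i,j-1}$, which preserves the invariant.

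*Axis decoding.* The decoder next visits $(0,m),\dots,(0,1)$. In each right block it guesses a vector of minimum weight with the known syndrome. The guess is exact if the block has at most $s$ errors. Otherwise the difference is a codeword and moves one level down by (3).

By Lemma 4.3, the errors arriving from the interior are $O(\varepsilon)$-sparse. If the input errors are $(\eta_0/2)$-sparse, the union is $\eta_0$-sparse for small $\varepsilon_1$. Corollary 4.2 then gives $z_{0,0}=0$.

*Correction.* The decoder returns an $X$-operator on $\Omega_{m,0}$ that cancels the components $(i,0)$ of the effect of its guesses. What remains is $z_{i,0}$ at each level $i$. For $i\ge1$ these vectors come only from the slips, and they are $O(\varepsilon)$-sparse by Lemma 4.3.

The decoder performs $m^{O(1)}$ passes, each consisting of constant-size operations on $O(N_0)$ symbols. This gives its width and depth. ∎

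Axis decoding alone also defines the ideal *recovery*: invert a ladder, measure its checks and pads, and correct the data. On a form with $\eta_0$-sparse errors, each of its Kraus operators gives a scalar times the identity. Its $X$-part is a classical *readout* function, with the same size bounds, which recovers the logical basis value from a measured register.

### 4.4 Logical gates

We use a constant number of registers in $A$-form and four primitives.

1. **Weighted phases.** For any weights $w_\omega\in\mathbb F_q$, apply $(-1)^{\operatorname{Tr}\sum_\omega w_\omega x_\omega y_\omega z_\omega}$ to three registers, or the analogous phase to one or two. A product of three encoding polynomials has degree less than $D$. Any weighted sum of its data values is therefore a weighted sum of its output values. Repeating this at every layer gives a gate of the same kind on $\Omega_{m,0}$.
2. **Translation.** Multiply all $G$-coordinates of a register on the right by a fixed element. This commutes with the left ladder.
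3. **Fourier transform.** Transform every physical qudit of a register. This transforms every logical qudit and leaves the register in $A^*$-form.
4. **Preparation.** Reset all of $\Omega_{0,m}$ and transfer to $A$-form. The projector onto the all-zero string is an average of $Z$-operators. Hence the reset state is a linear combination of $B$-forms of logical zero with only $Z$-errors. Lemma 4.4 leaves at most a logical $Z$-error, which fixes logical zero.

After each primitive we transfer every register to $B$-form and then to $A$-form. Phases act position by position at every level. They turn $\eta$-sparse errors into linear combinations of $3\eta$-sparse errors. Translations and Fourier transforms preserve sparsity.

**Lemma 4.5.** *One logical layer can be performed with $O(\log k)$ primitives.*

*Proof.* Store each logical qubit in the first bit of a qudit $(1,g,1)$ of a data register. Conjugating weighted phases by a Fourier transform gives $z\mapsto z+wxy$, $z\mapsto z+wx$ and $z\mapsto z+w$ at any chosen positions. Every function over $\mathbb F_q$ is a polynomial. With a constant number of clean registers, reversible evaluation therefore gives any fixed classical reversible gate at chosen positions.

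To apply $H$ to chosen qubits, swap them into a scratch register, transform that register, and swap them back. The scratch register remains in a fixed product state.

It remains to align the operands by permuting $G$. Choose a subgroup $G'$ of index two and $\tau\notin G'$. The Beneš construction [21] writes any permutation as swaps on the pairs $\{g,g\tau\}$ with $g\in G'$, permutations within the two cosets, and further swaps on those pairs. Recursing in all left cosets at once gives $O(\log|G|)$ rounds. Each round uses one translation, its inverse and $O(1)$ swaps at chosen positions. ∎

## 5 Implementing the interface with hidden coins

This section proves Proposition 3.2. Put $h=2^{\lceil2\sqrt{\log W}\rceil}$ and $n=4h$. Let $u$ be least with $h^u\ge W$. Then $2^u\le n$ and $W\le n^u\le Wn^3$. Let $\mathbb F$ be the field with $n$ elements, and let $\mathcal H$ be an additive subgroup of size $h$.

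### 5.1 Sites and words

The controller has a *site* for each point of $\mathbb F^u$, storing $n^{O(1)}$ bits. A *round* in direction $i$ updates each line parallel to axis $i$ by its own circuit of size $n^{O(1)}$, which first resets its scratch bits.

We charge a fault in such a circuit as one *hit* on each of the line's $n$ sites. A hit reveals the site's old state and its correct new state, and lets the adversary replace the new state. This only strengthens the adversary. There are at most $nF$ hits.

A level-$\ell$ *node* is a set of sites obtained by fixing the last $u-\ell$ coordinates. Its $n$ children also fix coordinate $\ell$. A *word* on a node assigns a field element to each site. A *codeword* is a polynomial of degree less than $h$ in each of the $\ell$ variables. Its *message* is its restriction to $\mathcal H^\ell$.

A *sweep* processes directions $1,\dots,\ell$ in order. On each line it decodes to a nearest polynomial of degree less than $2h$, by subtracting an error that depends only on the syndrome. It then applies a linear map on such polynomials, the same for all lines in that direction.

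**Lemma 5.1** (Sweeps). *Suppose a word differs from a polynomial of individual degrees less than $2h$ on less than an $n^{-3}$ fraction of a node. After a sweep with $f$ hits, at most $n^3f$ symbols differ from the ideal result.*

*Proof.* A line with at most $n/4$ errors is decoded correctly. Keep one set of marks for the initial errors and another for the hits. For each set separately, a line becomes fully marked if it has more than $n/8$ marks, and unmarked otherwise. The two sets cover all errors, and each grows by a factor of at most $8$ per round.

After direction $i$, the first set is a union of level-$i$ nodes. Its final density is below $8^\ell n^{-3}\le1$, so it ends empty. The second set ends with at most $8^\ell f\le n^3f$ sites. ∎

**Lemma 5.2** (Testing; proof in Appendix B). *Consider a tensor product of $\ell\le u$ linear codes of length $n$, each of relative distance at least $1/2$. For a word, let $\nu$ be the sum over directions of the fraction of lines that violate their code. If $\nu\le n^{-4}$, the word is within relative distance $n^2\nu$ of the product code.*

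To *average* numbers in $[0,1]$ over a node, replace them by their line means in each direction in turn. Malformed values are clipped to $[0,1]$. Averaging does not increase $\ell_1$-distance, so each hit adds at most $1$ to the total error of the resulting estimates.

### 5.2 Encoding the input

In stage 0, the input is placed on $\mathcal H^u$ and padded with zeros to form the *data word*. For each label $j\in\{0,\dots,u-1\}$, every site also draws two uniform symbols. These form the two *coin words* with label $j$.

In stage $\ell=1,\dots,u$, the *live* words are the data word and the coin words with labels at least $\ell$. Each level-$\ell$ node performs the following for all live words in parallel. Write its sites as $(z,b)$, where $b$ names the child.

> 1. **Copy.** For each $a\in\mathcal H$, let $w_a(z,b)$ be the symbol of child $a$ at $z$. Ideally, $w_a$ has degree less than $h$ in the first $\ell-1$ directions and is constant in the last.
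> 2. **Test.** Each site finds the fraction of its $\ell$ lines on which $w_a$ violates these conditions. Average these fractions. A site votes $1$ on $w_a$ if its estimate is at most $\vartheta=n^{-7}$, and $0$ otherwise.
> 3. **Agree.** Run one phase for each child $b$. First average the votes. Then child $b$ opens its coin $c$, which is copied along direction $\ell$. A site's new vote is $1$ exactly when its estimate exceeds $(1+c)/3$.
> 4. **Merge.** Site $(z,b)$ computes $\sum_a\chi_a(b)w_a(z,b)$ over those $a$ for which it votes $1$. Here $(\chi_a)$ is the Lagrange basis on $\mathcal H$.
> 5. **Clean.** Sweep with the identity map.

To open its coin, a child multiplies its two words with label $\ell-1$ pointwise. It sweeps with the map that sends a polynomial $P$ to the constant $\sum_{a\in\mathcal H}P(a)$, and takes the trace to $\mathbb F_2$. If the two messages are $x,x'$, the ideal result at every site is
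$$c=\operatorname{Tr}\langle x,x'\rangle.$$
One coin serves all the votes of a phase.

### 5.3 One stage

A level-$\ell$ node is *light* as long as it has received at most $n^{-13}64^{-\ell}n^\ell$ hits in total. It is *lost* if it is not light at the end of stage $\ell$. While a node is light, at most a $64^{-i}$ fraction of its descendants $i$ levels down are not light.

Fix a node that is not lost, and let $f$ count its hits through the end of its stage. In a phase, at most $6f$ estimates are wrong by $1/6$ or more. This gives two facts about each vote.

- **(V1)** If at least $5/6$ of the sites start a phase with the same vote, all but $7f$ end with that vote, whatever coins they receive.
- **(V2)** Call $c=1$ *favorable* if at most half the sites start with vote $1$, and call $c=0$ favorable otherwise. If all but $2n^4f$ sites receive the favorable coin, all but $3n^4f$ end with the same vote.

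Both exceptional sets contain less than $1/6$ of the node. A *dissenter* is a site whose final vote differs from the majority. We say that *agreement fails* at a node that is not lost if one of its votes has more than $3n^4f$ dissenters.

**Lemma 5.3.** *Suppose agreement fails nowhere through stage $\ell$. At a level-$\ell$ node that is not lost, each live word ends the stage within $n^3f$ symbols of a codeword. Its message equals the initial symbols outside the lost descendants.*

*Proof.* For $\ell=0$ the node has no hits. Let $\ell\ge1$, and consider $w_a$ at the end of step 1. A later hit changes the local test fractions by at most $2n$ in total. Hence at most $4n^8f$ sites, less than $1/6$ of the node, have a test estimate wrong by more than $\vartheta/2$ or an overwritten vote.

If child $a$ is not lost, induction shows that $w_a$ has at most $2n^4f$ errors. Its mean violation fraction is at most $2n^{-8}\le\vartheta/2$. By (V1), the final majority accepts it.

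Conversely, if the final majority accepts $w_a$, then (V1) shows that its mean violation fraction is at most $2\vartheta$. Thus $\nu\le n^{-6}$. By Lemma 5.2, $w_a$ is within relative distance $n^{-4}$ of a repeated codeword. That codeword is unique, since the product code has relative distance at least $2^{-\ell}\ge1/n$.

Merging these repeated codewords over the accepted children gives a codeword. Its message consists of their messages and of zeros for the rejected children. The actual merge differs from it on a fraction at most $h(n^{-4}+5n^{-9})<n^{-3}$. Lemma 5.1 finishes the proof. ∎

### 5.4 Fresh coins

We may assume that the adversary is deterministic. Fix a stage $\ell$ and put $j=\ell-1$. For the analysis, the *view* at a given time consists of:

- the input and all random symbols with labels other than $j$;
- everything revealed by hits;
- at each past merge, the symbol of $w_a$ held by each dissenter on $w_a$;
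- all random symbols of the label-$j$ pairs whose opening has begun.

**Lemma 5.4.** *Through step 3 of stage $\ell$, the view determines all hits and votes. Suppose that agreement failed nowhere in earlier stages and that child $b$ is light when its phase starts. Conditional on the view at that time, its ideal coin takes each value with probability at least $1/4$.*

*Proof.* We first show that only affine information about an unopened word is revealed. We then bound its dimension.

*The revealed information is affine.* We maintain that each unopened label-$j$ word, and each copy $w_a$ of one, has the form
$$\text{(a codeword depending linearly on the word's random symbols in that node)}+\text{(a known word)}.$$
For a copy, the codeword is a repeated one. "Known" means determined by the view, and the linear map is also known.

This holds initially and is preserved by copying. A hit reveals a symbol before changing it, so the change is known. All syndromes are known, and hence so are the test results, the votes, and the changes made in cleaning. A merge differs from the merge by majority votes only through the dissenters' symbols, which are known. The form is therefore preserved, even in lost nodes.

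Consequently, given the view, the random symbols of the two words of $b$ are uniform on a product of two affine spaces. Each symbol of the messages $x,x'$ is a known constant plus either zero or the initial symbol at that position.

*Its dimension is small.* Condition further on all random symbols in lost descendants of $b$. At distance $i$ below $b$ there are at most $(n/64)^i=(h/16)^i$ lost nodes. Together they contain at most a fraction $\sum_{i\ge1}16^{-i}=1/15$ of the $h^j$ message positions.

The constraints revealed by dissenters in lost nodes now hold automatically. Let $f$ count the hits on $b$ so far. For each word, the hits impose at most $nf$ constraints, and the other dissenters impose at most $uh\cdot3n^4f$. The total is at most
$$n^6f\le n^{-7}4^jh^j\le h^j/15.$$
By Lemma 5.3, $x$ and $x'$ are thus independent and uniform on affine spaces $\mathcal A,\mathcal A'\subseteq\mathbb F^{h^j}$ of codimension at most $2h^j/15$.

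The matrix $\big((-1)^{\operatorname{Tr}\langle x,x'\rangle}\big)_{x,x'}$ has orthogonal rows. Therefore
$$\big|\mathbb E(-1)^c\big|\le\sqrt{\frac{n^{h^j}}{|\mathcal A|\,|\mathcal A'|}}\le n^{-1/3}\le\tfrac12.\qquad∎$$

**Lemma 5.5.** *Agreement fails somewhere with probability at most $n^{u+2}e^{-n/32}$.*

*Proof.* Fix a node and one of its votes. Call a phase *lucky* if agreement failed in an earlier stage, if its child is not light at the start, or if the child's ideal coin is favorable. By Lemma 5.4, each phase is lucky with conditional probability at least $1/4$. By Hoeffding's bound, at least $n/8$ phases are lucky, except with probability $e^{-n/32}$.

Suppose this happens, no earlier stage failed, and the node is not lost. At most $n/64$ of its children cease to be light by the end of the stage. So some child remains light and has a favorable coin. By Lemmas 5.3 and 5.1, its opening delivers that coin to all but $2n^4f$ sites. Now (V2) establishes agreement and (V1) preserves it.

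A union bound over at most $n^{u+2}$ choices of node, word and child bounds the probability of a first failure. ∎

### 5.5 Evaluating the function

*Proof of Proposition 3.2.* Take $\Lambda$ to be a sufficiently large fixed power of $n$. Since $64^u\le n^6$ and $nF\le n^{-19}W$, the root remains light throughout. Suppose agreement never fails.

At each level, the lost nodes cover at most $n^{19}\cdot nF$ sites. By Lemma 5.3, the root's data word is close to a codeword whose message differs from the input in at most $n^{21}F$ positions.

We now compute on messages. Each operation ends with a sweep.

- Addition of words adds messages.
- For multiplication, multiply pointwise and let the sweep reduce each variable modulo $\prod_{a\in\mathcal H}(X-a)$. One factor may be a hard-wired codeword, which lets us mask positions.
- A sweep with $P(X)\mapsto P(X+a_i)$ in direction $i$ translates the message by $(a_1,\dots,a_u)\in\mathcal H^u$.

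By induction and Lemma 5.1, each stored word has at most $2n^4F$ errors, and the input of every sweep has error density below $n^{-3}$.

First raise the data message to the power $n-1$, which makes it a Boolean string $y'$. Masks and translations implement any permutation in $O(\log W)$ operations, by the Beneš construction. Hence each layer of the Boolean circuit takes $O(\log W)$ operations on a constant number of words. Finally, output the symbols at the message positions. They differ from $f(y')$ in at most $2n^4F$ places.

The width is $Wn^{O(1)}$ and the depth is $dn^{O(1)}$. For large $W$, Lemma 5.5 gives the stated failure probability. ∎

## 6 Parameters and complexity

*Proof of Theorem 1.* Compile $U$ by Lemma 4.5. Implement every decoder by Proposition 3.2, with $W=N_0m^{O(1)}$. Pass every idle classical bit through a classical identity gate in each layer.

*Parameters.* An *epoch* consists of one primitive and the transfers that follow it. There are $O(T\log k)$ epochs, each of depth at most $\Delta=\Lambda m^{O(1)}$. The width is $N=O(W\Lambda)$, which is at most $k^{1+\delta}$ for large $k$.

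Fix $\varepsilon\le\min\{\varepsilon_1,\eta_0/2,1/100\}$ with $3c_1\varepsilon\le\eta_0/2$. For a large constant $c_2$, put
$$t=\left\lfloor\frac{\varepsilon N_0}{c_2\Lambda\Delta}\right\rfloor=\frac{N}{2^{O(\sqrt{\log k})}}.$$
Two consecutive epochs contain at most $F=2t\Delta$ faults.

*The controllers succeed.* Controller bits are measured before and after every attack. The adversary and the quantum registers therefore interact with a controller only by supplying its input and by reading and writing classical bits. Such an interaction is a randomized adaptive strategy, so Proposition 3.2 applies. By a union bound, all controller runs succeed except with probability $\xi$, for every input state.

*Successful histories are exact.* Fix a *history*, consisting of the attacked sets and all classical values, in which all controllers succeed. Expand the attacks on quantum wires in Pauli operators, with coefficients acting on the adversary's memory. A fault inside a primitive moves to its end as an operator on $O(1)$ qubits, which we expand again.

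In every term, each transfer has $O(\Lambda F)\le\varepsilon N_0$ slips. These include the changes from $y$ to $y'$ and the errors in the controller's output. By Lemma 4.4 and induction, every transfer receives $3c_1\varepsilon$-sparse errors and leaves $c_1\varepsilon$-sparse errors. Preparation is covered by Section 4.4.

Thus every Kraus operator of the history is a linear combination of encodings with $\eta_0$-sparse errors, composed with the intended logical operation. After recovery it is a scalar multiple of $U$. The other histories have total probability at most $\xi$. This proves (a).

For (b), prepare all registers by primitive 4 and measure the data register at the end. One more controller computes the readout and copies the first logical bit $W$ times. Every possible measured string is an encoded basis value with sparse errors. Changing $O(\Lambda F)$ further bits keeps these errors $\eta_0$-sparse, so it does not change the readout. On success, all but $\Lambda F\le W/100$ output bits equal the bit that ideal recovery and measurement would give. ∎

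## 7 Zero error is impossible

We pull the observable that distinguishes $S_0$ from $S_1$ back to the input, and show that it cannot disturb the initial state.

*Proof of Theorem 2.* Dilate each gate $g$ to an isometry $V_g$ with its own fresh environment. Idle qubits count as identity gates. Let $V_\tau$ be the tensor product of these isometries in layer $\tau$, for $\tau=1,\dots,d$. Let $\mathcal E_r$ be the span of the operators on at most $r$ circuit qubits, and define subspaces
$$R_0=\operatorname{span}\{|0^N\rangle\},\qquad R_\tau=\operatorname{span}\,V_\tau\mathcal E_3R_{\tau-1}.$$
By hypothesis and linearity, every vector of $R_d$ is supported on $S_0\cup S_1$.

Let $O_d$ project onto the strings within distance $3$ of $S_0$, and put $O_{\tau-1}=V_\tau^\dagger O_\tau V_\tau$. These operators act only on circuit qubits. We prove by backward induction that
$$O_\tau E\phi=EO_\tau\phi\qquad(\phi\in R_\tau,\ E\in\mathcal E_3).\tag{4}$$
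For $\tau=d$, both sides equal $E$ applied to the part of $\phi$ on $S_0$. By linearity, (4) also holds when $E$ acts additionally on the environment.

Assume (4) at $\tau$, and take $\chi\in\mathcal E_3R_{\tau-1}$. Each projector $V_gV_g^\dagger$ fixes $V_\tau\chi\in R_\tau$. By (4), it also fixes $O_\tau V_\tau\chi$. The product of these projectors is $V_\tau V_\tau^\dagger$, so
$$V_\tau O_{\tau-1}\chi=O_\tau V_\tau\chi.\tag{5}$$

Now let $E$ act on one input qubit of a gate $g$, and put $\tilde E=V_gEV_g^\dagger$. Then $V_\tau E=\tilde EV_\tau$. For $\chi\in\mathcal E_2R_{\tau-1}$, equations (4) and (5) give
$$V_\tau O_{\tau-1}E\chi=O_\tau\tilde EV_\tau\chi=\tilde EO_\tau V_\tau\chi=V_\tau EO_{\tau-1}\chi.$$
Cancel $V_\tau$. Applying this identity to the three factors of a Pauli operator proves (4) at $\tau-1$.

At $\tau=0$, equation (4) shows that every one-qubit $Z$ fixes $O_0|0^N\rangle$. So $|0^N\rangle$ is an eigenvector of $O_0$. By (5), the fault-free final state is an eigenvector of the projector $O_d$. It is therefore supported on just one of the two sets. ∎

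## 8 Conclusions and open problems

Quantum computation can withstand almost-linear adversarial noise without any reliable component. The subpolynomial loss in our tolerance comes from the classical controller. Can a circuit in this model tolerate a constant fraction of faults per step, or a $1/\operatorname{polylog}N$ fraction?

Our guarantee concerns an adversary that acts in time order and learns only from the qubits it corrupts. Theorem 2 shows that some failing branch must exist whenever the output is random. We therefore claim no consequence for quantum PCPs. Such an application would need a circuit-to-Hamiltonian mapping that controls the weight of rare branches.

## Appendix A. Local codes

*Proof of Lemma 3.1.* Choose $M_B$ uniformly from $GL_D(\mathbb F_q)$, with $p$ pads and $4p$ checks. Each choice of $C'$ is then a uniform subspace of codimension at least $p$. It contains $\rho$ given independent vectors with probability at most $q^{-p\rho}$. In particular, its distance exceeds $6s$ except with probability $2^Dq^{6s-p}$.

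*Rigidity.* We show that the following holds with probability tending to one as $q$ grows.

> **(R)** Let $H_1zH_2^{\mathsf T}=0$. Obtain $z^\circ$ from $z$ by zeroing a set $I$ of at most $2s$ rows and a set $J$ of at most $2s$ columns. If every row and column of $z^\circ$ has weight at most $2s$, then $z^\circ=0$.

Fix $I$, $J$ and the column supports $S_1,\dots,S_D$ of a nonzero $z^\circ$. Let $\bar H$ be the quotient map by $C+\mathbb F_q^I$. Since $C$ has distance greater than $p$, this map is injective on any $p-2s$ coordinates outside $I$. So $\bar Hz^\circ$ has rank $\rho\ge1$.

We count the matrices $z^\circ$ with a given $\rho$. There are at most $2^Dq^{2s\rho}$ ways to specify $\rho$ columns whose images span the column space $\mathcal Z$ of $\bar Hz^\circ$. Column $j$ must then lie in
$$Z_j=\{v\in\mathbb F_q^{S_j}:\bar Hv\in\mathcal Z\}.$$
Let $d_j=\dim Z_j$, and choose a set $T_j\subseteq S_j$ of $d_j$ coordinates onto which $Z_j$ projects bijectively.

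Draw $48$ independent uniform column indices. Their supports cover at most $96s\le p-2s$ coordinates, so the sum of their spaces $Z_j$ has dimension at most $\rho$. From each drawn $T_j$, delete the coordinates covered by the supports of the other draws. The sum projects onto all the remaining coordinates. A coordinate is deleted with probability at most $47\cdot2s/D<1/2$. Taking expectations gives
$$\rho\ge\frac{24}{D}\sum_jd_j,\qquad\text{so}\qquad\sum_jd_j\le\rho p/4.$$

If $z$ violates (R), the rows of $\bar Hz$ lie in $C'$. Hence $\rho$ independent rows of $\bar Hz^\circ$ extend over $J$ to vectors of $C'$. For a fixed $z^\circ$, this has probability at most $q^{2s\rho-p\rho}$. The total failure probability is at most
$$2^{D^2+3D}\sum_{\rho=1}^Dq^{\rho(4s+p/4-p)},$$
which tends to zero. Fix $q$ and $M_B$ that work for all four pairs of codes.

*Decomposition.* Take $H_1$ of full row rank, with a right inverse $Q$. If $z$ has zero syndrome, then $b=QH_1z$ has rows in $C'$, and $a=z-b$ has columns in $C$.

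Suppose also that $z$ is supported on the union of rows $I$ and columns $J$, with $|I|,|J|\le2s$. As $H_1$ is injective on $\mathbb F_q^I$, we can choose $Q$ so that $QH_1$ fixes this space. Then $a$ is supported on the columns $J$. A row of $b$ outside $I$ is a codeword supported on $J$, and so is zero.

*The decoder.* Call a matrix *tame* if it has at most $s$ heavy rows and at most $s$ heavy columns. If no tame matrix has the given syndrome, return any matrix with that syndrome. Otherwise fix a tame one, $z_0$. Let $a_0$ consist of nearest codewords of $C$ to its columns, and $b_0$ of nearest codewords of $C'$ to its rows. Return $\hat z=z_0-a_0-b_0$.

Let $z$ be tame with the same syndrome. By (R) and the decomposition, $z-z_0=a+b$, with $a$ supported on at most $2s$ columns and $b$ on at most $2s$ rows. If row $i$ of $z$ is not heavy, row $i$ of $z_0$ is within distance $3s$ of row $i$ of $-b$. Hence row $i$ of $b+b_0$ vanishes. The same argument applies to columns, so
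$$z-\hat z=(a+a_0)+(b+b_0)$$
is the required decomposition. ∎

## Appendix B. Testing tensor codes

*Proof of Lemma 5.2.* We prove by induction that $\nu\le6^{-\ell}/n$ implies relative distance at most $3^\ell\nu$. This suffices because $2^\ell\le n$. The case $\ell=0$ is trivial.

Slice the word by its last coordinate. Call a slice *good* if its own value of $\nu$ is at most $6^{-(\ell-1)}/n$. At most $n/6$ slices are not good. Correct the good slices by induction, changing at most a $3^{\ell-1}\nu$ fraction of all symbols.

In the last direction, the fraction of lines that were violated or have been changed is at most $\nu+n3^{\ell-1}\nu<2^{-(\ell-1)}$. Take a parity check of the last code supported on the good slices. Applied to the corrected slices, it gives a codeword of the first $\ell-1$ factors. This codeword has weight below their minimum distance, so it is zero. The corrected slices therefore extend to a codeword $P$ of the full product.

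A line of the original word in the last direction that is not violated either equals $P$ or differs from it in at least $n/2$ places. At least two thirds of these places lie in good slices. The total relative distance is thus at most $\nu+\frac32\,3^{\ell-1}\nu\le3^\ell\nu$. ∎
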